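# Non-vanishing of twisted central $L$-values on $\mathrm{GL}_{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a regular algebraic, essentially self-dual cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_{\mathbb Q})$ whose central point is critical. We prove that $L(1/2,\Pi\otimes\chi)\neq0$ for infinitely many Dirichlet characters $\chi$. We need neither an ordinary prime nor a non-central critical value. The only hypothesis concerns the Galois image. It is conjectured always to hold, and is known for all odd $n$, for all $n\le7$, and for all $\Pi$ of Iwahori level. The result includes every odd symmetric power of every non-CM elliptic curve over $\mathbb Q$.

## 1. Introduction

Throughout, $\Pi$ is a unitary cuspidal automorphic representation of $\mathrm{GL}_{2n}(\mathbb A_{\mathbb Q})$ such that:

* $\Pi^\vee\simeq\Pi\otimes\mu$ for a character $\mu$ of finite order;
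* the parameter of $\Pi_\infty$ restricts to $\bigoplus_i(z/\bar z)^{\pm\kappa_i}$ on $\mathbb C^\times$, with $\kappa_1>\dots>\kappa_n>0$ in $\frac12+\mathbb Z$.

Then $s=1/2$ is critical, and it is the only critical point when $\kappa_n=1/2$. Main conjectures such as that of Lei and Ray [LR] require the $p$-adic $L$-functions to be non-zero. A prior question, already assumed away by Ash and Ginzburg [AG], is whether *any* twisted central value is non-zero.

**Previous results.** The case $n=1$ is due to Shimura and Rohrlich. Radziwiłł and Yang [RY] settled $\mathrm{GL}_4$, which they describe as the limit of analytic methods. For general $n$ and $\Pi$ of symplectic type, Dimitrov, Januszewski and Raghuram [DJR] prove non-vanishing when $\kappa_n>1/2$ and $\Pi$ is ordinary at some prime. Rockwood, and Lei and Ray, treat special non-ordinary slopes. Their non-vanishing statements again come from a non-central critical value. None of these results applies to the fifth symmetric power of an elliptic curve.

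Let $(V_\lambda)$ be the compatible system of $\Pi$. Consider two conditions.

* **(H1)** $V_\lambda$ is absolutely irreducible for all $\lambda$ above a density one set of primes.
* **(H2)** The Zariski closure of the projective image of $V_\lambda$ is connected.

**Theorem A.** *Let $\Pi_1,\dots,\Pi_s$ be as above, of arbitrary ranks. Suppose that all satisfy (H1), or that all satisfy (H2). Let $\mathfrak f\geq 1$. There are infinitely many primitive Dirichlet characters $\chi$ of each parity, of conductor prime to $\mathfrak f$, such that*
$$\prod_i L(\tfrac12,\Pi_i\otimes\chi)\ne0 .$$

Condition (H1) is conjectured always to hold. It is known:

* if $n$ is odd or twice a prime (Feng–Whitmore and Dai; see [Dai, Thm. 1.2]);
* if $n\le 3$ [Hui];
* if some finite component of $\Pi$ is square-integrable [TY].

Condition (H2) holds if every $\Pi_v$ has an Iwahori-fixed vector, because the field cut out by the component group is then everywhere unramified. I do not know how to remove both conditions for every $n$. The first rank in which a hypothesis remains is $\mathrm{GL}_{16}$.

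**Corollary 1.** *Let $f$ be a non-CM newform of even weight, for instance that of an elliptic curve, and let $M\geq1$. For infinitely many $\chi$, the central values of $L(s,\mathrm{Sym}^mf\otimes\chi)$ are non-zero for all odd $m\le M$.*

Indeed, these symmetric powers are cuspidal [NT], and their Galois representations are irreducible.

**Corollary 2.** *Let $\Pi$ be of symplectic type, satisfy (H1) or (H2), and be unramified at an odd prime $q$. There is $\chi$ of conductor prime to $q$ such that the $q$-adic $L$-functions of $\Pi\otimes\chi$ constructed in [DJR, BDW] are non-zero on every component of weight space. If $\Pi$ is ordinary at $q$, then $L(\frac12,\Pi\otimes\chi\nu)\neq0$ for all but finitely many $\nu$ of $q$-power conductor.*

For this, apply Theorem A to the twists of $\Pi$ by the characters of conductor $q^2$. In the ordinary case, then apply Weierstrass preparation.

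**Method.** Theorem B below says that a vanishing central value forces one of a countable list of Selmer groups to be non-zero. Theorem C produces a single twist that kills the whole list.

Theorem B uses Eisenstein congruences, following Ribet, Bellaïche–Chenevier [BC], Skinner–Urban [SU] and Wan [Wan]. The converse theorems of [SU] and [Wan] assume $\kappa_n>1/2$, and also a conjugate self-dual twist or ordinarity, respectively. Wan's main difficulty is to show that a $p$-adic Klingen Eisenstein series on $U(n+1,n+1)$ is non-zero.

We avoid that question by building such series on *all* the groups $U(n+r,n+r)$. They behave like a Rallis tower of theta lifts. The bottom one vanishes with the $L$-value, some higher one is non-zero, and the first non-zero one is cuspidal.

Theorem C develops the twisting method of Mazur and Rubin [MR], using ultraprimes as in [Sw].

We use Mok's classification [Mok] and the theorem of [CLH] as published. Both rest on the stabilized twisted trace formula, and hence on the twisted weighted fundamental lemma.

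## 2. Good primes and the converse theorem

We use geometric Frobenius elements. Hodge–Tate weights are the jumps of the Hodge filtration, so $\mathbb Q_p(1)$ has Hodge–Tate weight $-1$ and motivic weight $-2$. We fix $\mathbb C\simeq\mathbb C_p$ and enlarge coefficient fields freely.

Let $V$ be the $p$-adic representation with $L(s,V)=L(s+\frac12,\Pi^\vee)$. It is pure of weight $-1$, with Hodge–Tate weights $\pm\kappa_i-\frac12$ [BLGGT, Thm. 2.1.1]. Complex conjugation has trace zero on it [CLH].

Let $K$ be an imaginary quadratic field with character $\varepsilon$, such that the base change $\Pi_K$ is cuspidal. This excludes finitely many $K$. Extend the even one of $\mu^{-1},\mu^{-1}\varepsilon$ to a finite order Hecke character $\psi$ of $K$. Thus $\psi\psi^c=\mu_K^{-1}$.

Call an odd prime $p$ **good** if:

1. $p$ splits as $\mathfrak p\bar{\mathfrak p}$ in $K$, and $\Pi,\psi$ are unramified at $p$;
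2. $V$ is absolutely irreducible, and hence so is $V|_{G_K}$;
3. $D_{\rm cris}(V)$ has a $\varphi$-stable Lagrangian subspace $D^+$ with $D^+\cap\mathrm{Fil}^0=0$, such that $\det(\varphi|D^+)$ is a simple eigenvalue on $\bigwedge^nD_{\rm cris}(V)$.

**Lemma 2.1.** *Under the hypotheses of Theorem A, for all but finitely many $K$ there are infinitely many primes good for every $\Pi_i$.*

*Proof.* Let $\mathbf G_\lambda$ be the Zariski closure of the Galois image times the scalars. By theorems of Serre (recalled in [Dai, §2]), its formal character and the field $L$ cut out by its component group are independent of $\lambda$.

Call $g\in G_L$ generic if, on both $V_\lambda$ and $\bigwedge^nV_\lambda$, it has as many distinct eigenvalues as a maximal torus has distinct weights. For fixed $\lambda$ this is an open dense condition.

Under (H1), Chebotarev gives a positive density of primes $p$ that split in $LK$, have generic Frobenius, and satisfy (2). Under (H2) we have $L=\mathbb Q$. By [PT, Thm. 1.7] there is a Galois CM field $M$ such that (2) holds, outside a set of density zero, whenever $\mathrm{Frob}_p$ is complex conjugation on $M$. So such primes again exist if $K\not\subset M$. Taking composita treats all $\Pi_i$ at once.

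It remains to check (3). By the Tannakian formalism, $\varphi$ is an element of $\mathbf G^\circ$, and the Hodge filtration is defined by a cocharacter of $\mathbf G^\circ$. The weights of $V$ are distinct, since its Hodge–Tate weights are. So $\varphi$ lies in a maximal torus $T$ and separates the distinct weights of $\bigwedge^nV$.

The Weyl translates of the big cell cover the flag variety. Hence some parabolic $P\supset T$ is opposite to the stabilizer of the filtration. This gives a cocharacter splitting the filtration. Let $D^+$ be the sum of its negative weight spaces. It is $P$-stable, Lagrangian, and complementary to $\mathrm{Fil}^0$.

After conjugating the cocharacter into $T$ inside $P$, the line $\bigwedge^nD^+$ is its entire lowest weight space. So the $T$-weight of this line has multiplicity one. ∎

Fix a good $p$ and a Dirichlet character $\chi$ unramified at $p$. Put
$$W=V\otimes\chi^{-1},\qquad\theta=\mu\chi^{-2},\qquad\xi=\psi\chi_K .$$
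Then $W\simeq W^\vee\otimes\theta(1)$ and $\xi\xi^c=\theta_K^{-1}$. Let $S\not\ni p$ be a finite set of primes such that:

**(S)** $K,\Pi,\psi,\chi$ are unramified outside $S$; the ring $R=\mathcal O_K[1/S]$ is principal; and $\theta_v\notin\{1,\varepsilon_v\}$ for all $v\in S$.

Write $D(\cdot)$ for the $(\varphi,\Gamma)$-module over the Robba ring $\mathcal R$. Let $\mathcal D^+\subset D(W)$ be the saturated submodule defined by $D^+$. Its Hodge–Tate weights are the $-\kappa_i-\frac12$. Write $\det\mathcal D^+=\mathcal R(\delta^+)$.

Let $L_j\subset H^1(\mathbb Q_p,W(j))$ be the image of $H^1(\mathcal D^+(j))$. Purity and the Euler characteristic formula give $\dim L_j=n$. Define
$$\mathrm{Sel}(W(j))=\{c\in H^1(G_{K,Sp},W(j)):c_{\mathfrak p},c_{\bar{\mathfrak p}}\in L_j\},$$
$$\mathrm{Sel}(\theta(j))=\{c\in H^1(G_{K,Sp},\theta(j)):c_{\mathfrak p}=c_{\bar{\mathfrak p}}=0\}.$$

**Theorem B.** *Let $p$ be good and assume (S). If $L(\frac12,\Pi\otimes\chi)L(\frac12,\Pi\otimes\chi\varepsilon)=0$, then $\mathrm{Sel}(W(j))\ne0$ for some $j\ge0$, or $\mathrm{Sel}(\theta(j))\neq0$ for some $j\ge1$.*

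The proof occupies §§4–7.

## 3. Killing infinitely many Selmer groups

**Theorem C.** *Let $p$ be odd, $E/\mathbb Q_p$ finite with integers $\mathcal O$, and $S\not\ni p$ finite. Let $W_1,\dots,W_s$ be absolutely irreducible $E$-representations of $G_{\mathbb Q,Sp}$ with lattices $T_i$. Let $e_i$ be integers prime to $p$. Assume:*

*(a) for $v\in S\cup\{p\}$, no Tate twist of the reduction of $T_i$ has a trivial $G_{\mathbb Q_v}$-constituent;*

*(b) for each $i$, some $\tau\in G_{\mathbb Q(\mu_{p^\infty})}$ has eigenvalues on $W_i$ in $E$, and every positive power of $\tau$ has distinct eigenvalues.*

*For $j\in\mathbb Z$, let $L_{ij}\subset H^1(\mathbb Q_p,W_i(j))$ be any subspace of dimension at most $\dim H^0(\mathbb R,W_i(j))$. Then there is a character $\chi_1$ of $p$-power order, trivial on $G_{\mathbb Q_p}$ and ramified at a set $Q$ disjoint from $S$, such that for all $i,j$*
$$\{c\in H^1(G_{\mathbb Q,SpQ},W_i(j)\otimes\chi_1^{e_i}):c_p\in L_{ij}\otimes E(\chi_1)\}=0 .$$

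*Proof.* **Ultraprimes.** Fix a non-principal ultrafilter on indices $\nu\in\mathbb N$. Limits and "almost all" refer to it. The group $\mathcal G=\prod_\nu G_{\mathbb Q}$ acts on continuous representations of $G_{\mathbb Q}$ through the limit map.

An ultraprime is a sequence of primes $q=(q_\nu)$ tending $p$-adically to $1$. Discrete logarithms modulo $q_\nu$ define $l_q:\mathcal G\to\mathbb Z_p$. Choose sequences $\mathrm{Fr}_q,\sigma_q$ of Frobenius and inertia elements, with $l_q(\sigma_q)=1$.

For a finite set $Q$ of ultraprimes, let $A_Q\subset\bigoplus_{q\in Q}\mathbb Z_pl_q$ consist of the homomorphisms killing $\mathrm{Frob}_p$. Put $\Lambda_Q=\mathcal O[[\mathrm{Hom}(A_Q,\mathbb Z_p)]]$. It carries a tautological character of $\mathcal G$.

Each finite module used below is a $G_{\mathbb Q,SpQ_\nu}$-module for almost all $\nu$, with cohomology of bounded order. Define its cohomology as the ultraproduct, and pass to inverse limits for lattices. Both operations are exact on finite groups. So long exact sequences, local duality, global reciprocity and the Greenberg–Wiles formula persist. Global $H^1$ embeds in $H^1(\mathcal G,-)$. Local cohomology at $q$ is that of the commuting pair $\mathrm{Fr}_q,\sigma_q$.

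**Selmer modules.** Let $\mathcal C$ be the set of triples $\mathfrak s=(i,\kappa,L)$, where:

* $\kappa$ is a continuous $\mathbb Z_p^\times$-valued character of $\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$;
* $L\subset H^1(\mathbb Q_p,T_i\kappa)$ is a direct summand of rank at most $\dim H^0(\mathbb R,W_i\kappa)$.

By (a), this local $H^1$ is free and commutes with reduction. So $\mathcal C$ is profinite. Also by (a), all local cohomology at $S$ vanishes.

Twist $T_i\kappa$ by the $e_i$-th power of the tautological character. Impose $L$ at $p$ and no condition at $Q$. Let $X_{\mathfrak s}$ be the dual of the resulting discrete Selmer group.

All relevant $H^0$ vanish, so $X_{\mathfrak s}$ is finitely generated over $\Lambda_Q$, and its formation commutes with quotients of $\Lambda_Q$. In particular $X_{\mathfrak s}/p^b$ depends only on $\mathfrak s\bmod p^b$. Its rank $r_Q(\mathfrak s)$ is the generic, and minimal, value of $\dim\mathrm{Sel}_Q(W_i\kappa x)$ for $x=\exp a$ with $a\in A_Q\otimes p\mathcal O$.

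Choose a set $Q_0$ of $[E:\mathbb Q_p]+2$ ultraprimes with $l_q(\mathrm{Frob}_p)\ne0$. They exist because $p$ is not a $p$-th power in $\mathbb Q(\mu_{p^\infty})$. Fix $0\ne a_0\in A_{Q_0}$. Call $Q\supset Q_0$ *admissible* if $a_0(\mathrm{Fr}_q)\ne0$ for all $q\in Q\setminus Q_0$. For each $q\in Q$, some element of $A_Q$ is then ramified at $q$.

**Step 1: if $Q\subset Q'$ are admissible, then $r_{Q'}\le r_Q$.** Take a generic $x$ for $Q$. For $q\in Q'\setminus Q$, the element $\mathrm{Fr}_q$ has no eigenvalue $1$ on $W_i\kappa x$, since $a_0(\mathrm{Fr}_q)\neq0$. So the two Selmer groups at $x$ agree.

**Step 2: if $r_Q(\mathfrak s)>0$, one more ultraprime lowers it.** Choose $x=\exp a$ generic, so that it computes $r_Q$, is ramified at all of $Q$, and $(a,a_0):\mathcal G\to\mathcal O\times\mathbb Z_p$ has open image. Put $M=W_i\kappa x$ and take $0\ne c\in\mathrm{Sel}_Q(M)$.

Local cohomology at $Q$ vanishes. By the bound on $\operatorname{rank}L$, the Greenberg–Wiles formula gives a non-zero class $c'$ in the dual Selmer group of $M^\vee(1)$.

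Let $\mathcal G'$ be the common kernel of $W_i$, $\mu_{p^\infty}$, $a$ and $a_0$. Inertia at $Q$ gives a central element of $\mathcal G/\mathcal G'$ that acts on $M$ and $M^\vee(1)$ by scalars other than $1$. So $c$ and $c'$ restrict to non-zero homomorphisms on $\mathcal G'$. By irreducibility their images span.

Replace $\tau$ by a power, so that one of its eigenvalues $\alpha$ is close to $1$. Multiply it by inertia at $Q$ so that $x(\tau)=\alpha^{-1}$ and $a_0(\tau)\ne0$. Then $M/(\tau-1)$ and $M^\vee(1)/(\tau-1)$ are lines. Multiplying $\tau$ by an element of $\mathcal G'$, we make $c(\tau)$ and $c'(\tau)$ non-zero in these lines.

Chebotarev gives a new ultraprime $q$ whose Frobenius agrees with $\tau$ on all these data. The set $Q'=Q\cup\{q\}$ is admissible.

The class $c'_q$ spans the unramified line at $q$. By reciprocity every class of $\mathrm{Sel}_{Q'}(M)$ is unramified at $q$, so $\mathrm{Sel}_{Q'}(M)=\mathrm{Sel}_Q(M)$.

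Suppose $r_{Q'}=r_Q$. Then $X_{\mathfrak s}$ is locally free over $\Lambda_{Q'}$ at $x$. So $c$ lifts to first order in every direction $a'\in A_{Q'}$, which means $a'\cup c=0$. But the localization of this cup product at $q$ is $\pm a'(\sigma_q)c(\mathrm{Fr}_q)$. It is non-zero if $a'$ is ramified at $q$. Hence $r_{Q'}<r_Q$.

**Step 3: uniformity.** For each $\mathfrak s$, some admissible $Q$ makes $X_{\mathfrak s}$ torsion. Take $0\ne f\in\mathrm{Fitt}(X_{\mathfrak s})$. Let $\mu(f)$ be the least valuation of its coefficients, and take an integer $b>\mu(f)+1$. If $\mathfrak s'\equiv\mathfrak s\pmod{p^b}$, then $\mathrm{Fitt}(X_{\mathfrak s'})$ contains an element congruent to $f$ modulo $p^b$. So $X_{\mathfrak s'}$ is torsion too.

By compactness and Step 1, a single $Q$ works for all $\mathfrak s$. Repeating the argument with this $Q$, finitely many pairs $(f,b)$ cover $\mathcal C$.

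There is a finite order character $\zeta$ with $v_p(f(\zeta))<\mu(f)+1$ for all these $f$. To find it, pass to a $\mathbb Z_p$-quotient on which no $\mu(f)$ increases, and apply Weierstrass preparation. Hence one power $p^b$ kills every $X_{\mathfrak s}\otimes_\zeta\mathcal O[\zeta]$.

Thus the $\zeta$-twisted Selmer groups with $p^{b+1}$-torsion coefficients are killed by $p^b$. There are only finitely many of them. So the same holds for the actual Selmer groups at almost every index $\nu$, where $\zeta$ is a Dirichlet character $\chi_1$ trivial at $p$. The Selmer groups with divisible coefficients are then finite, as required. ∎

**Proof of Theorem A from Theorems B and C.** Choose $K$ of discriminant prime to $\mathfrak f$, and a common good prime $p\nmid\mathfrak f$. Choose $S_0\not\ni p$ containing the divisors of $\mathfrak f$ and all ramified primes, with $\mathcal O_K[1/S_0]$ principal.

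Take an odd prime $\ell\notin S_0\cup\{p\}$. Let $\chi_0$ have $\ell$-power conductor and very large $\ell$-power order. For each $\Pi_i$ consider
$$V\chi_0^{-1},\ V\chi_0^{-1}\varepsilon\quad(e=-1),\qquad \mu\chi_0^{-2},\ \mu\chi_0^{-2}\varepsilon\quad(e=-2).$$

Condition (a) holds on $S_0\cup\{p\}$ because $\chi_0(\mathrm{Frob}_v)$ has very large order prime to $p$. It holds at $\ell$ because of inertia.

For (b), take a generic element close to $1$ and multiply it by an element acting as a scalar, so as to make its cyclotomic character trivial. This is possible because a Hodge–Tate representation that is pure of non-zero weight has an open group of scalars in its image [Bo]. For the characters take $\tau=1$.

Apply Theorem C with the local conditions $L_j$ and $0$. This is allowed because complex conjugation has trace zero on $V$. Put $\chi=\chi_0\chi_1$ and $S=S_0\cup\{\ell\}\cup Q$. Then (S) holds.

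Each Selmer group over $K$ in Theorem B is the sum of two of the groups just killed. So the twists by $\chi$ and by $\chi\varepsilon$, which have opposite parities, have non-zero central value. Varying $\ell$ gives infinitely many characters. ∎

## 4. Standard facts on $U(m,m)$

Let $G_m=U(m,m)$ be the quasi-split unitary group of $K/\mathbb Q$. Write $[d]=\mathrm{diag}(d,d^{*-1})$ and $n(b)$ for the elements of its Siegel parabolic.

For $k$ even and a partition $a$, *weight $(k;a)$* means the representation $\tau\boxtimes\tau$ of $\mathrm{GL}_m\times\mathrm{GL}_m$, where $\tau=\det^{k/2}\otimes S_a$ and $S_a$ is the Schur functor. We say weight $k$ if $a=0$. Put
$$\lambda_i=k/2+a_i,\qquad|\lambda|=\sum_i\lambda_i,\qquad H(\lambda)=\sum_i(-\lambda_i+i-1).$$

Since $R$ is principal, holomorphic forms unramified outside $S$ are $G_m(\mathbb Z[1/S])$-equivariant functions
$$F(z,g)=\sum_{\beta\in\mathrm{Herm}_m(R)}a_F(\beta,g)\,e^{2\pi i\operatorname{tr}\beta z},\qquad g\in G_m(\mathbb Q_S).$$
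The elements $g=[y]$ meet all connected components. The Siegel operator $\Phi$ keeps the terms with $\beta=\mathrm{diag}(0,\beta')$. A form is cuspidal exactly when $\Phi(gF)=0$ for all $g$.

**Overconvergent forms.** Let $X$ be the minimal compactification at a neat level prime to $p$. Let $A$ lift a power of the Hasse invariant, with weight $h$ divisible by $2(p-1)$ and expansions congruent to $1$ modulo $p$. Put $X(v)=\{|A|\ge p^{-v}\}$.

Overconvergent forms are the sections of the coherent sheaf of modular forms on the affinoid $X(v)$, for some $v>0$. They are determined by their Fourier expansions. Classical forms of Siegel parahoric level $\Gamma_0(p)$ are overconvergent.

Since $A$ is ample, the quotients $F/A^i$ with $F$ classical are dense in each of these Banach spaces. The same holds for cusp forms. Siegel operators, restriction to $G_{m_1}\times G_{m_2}$, and covariant holomorphic differential operators are algebraic and compatible with the ordinary loci. So they act on overconvergent forms.

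Let $\varpi$ generate $\mathfrak pR$, and write $\langle y\rangle=y|y|_p$. The normalized Hecke operator $U$ of $\mathrm{diag}(p1_m,1_m)\in\mathrm{GL}_{2m}(K_{\mathfrak p})=G_m(\mathbb Q_p)$ is given by
$$a_{UF}(\beta,g)=\langle\varpi\bar\varpi\rangle^{-|\lambda|}\,a_F(\varpi\bar\varpi\beta,[\varpi]^{-1}g).\tag{4.1}$$
Define $\bar U$ in the same way with $\bar\varpi$. *Tame Hecke operators* are the spherical ones at split primes outside $S\cup\{p\}$.

We use the following known results.

**(F1) Coleman families** (see [Br, Bu]). The operators $U,\bar U$ are compact for small $v$. The operators $A^{-t}UA^t$ and $A^{-t}TA^t$, for $T$ tame, extend analytically to $t$ in a small $p$-adic disc about $0$. Hence their parts of bounded slope are finite free near $t=0$. A cuspidal eigensystem of finite slope and weight $(k;a)$ lies on a curve of cuspidal eigensystems of weight $(k+th;a)$, finite and surjective over a smaller disc.

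**(F2) Classicality** ([BPS]; see also [Br]). For fixed $a$ and bounded $U$-slope, overconvergent eigenforms of weight $(k;a)$ with $k\gg0$ are classical. Cuspidal ones are classical cusp forms.

**(F3) Galois representations** ([Mok], [BLGGT, Thm. 2.1.1], [Ca]). Let $\sigma$ be cuspidal of weight $(k;a)$ with $k\ge2m$, and of level $\Gamma_0(p)$ at $p$. There is a semisimple $\rho_\sigma$ of $G_{K,Sp}$ with $L^{Sp}(s,\rho_\sigma)=L^{Sp}(s+\frac12,\mathrm{BC}\,\sigma)$ and $\rho_\sigma^c\simeq\rho_\sigma^\vee(1)$. It has these properties.

* It is semistable above $p$, with Hodge–Tate weights $-\lambda_i+i-1$ and $\lambda_i-i$.
* It is a sum of blocks $\rho_i\oplus\rho_i(1)\oplus\dots\oplus\rho_i(d_i-1)$, with $\rho_i$ pure of weight $d_i-2$.
* Each eigenvalue of $U$ is $p^{-H(\lambda)}$ times a product of $m$ Frobenius eigenvalues at $\mathfrak p$. The same holds for $\bar U$ and $\bar{\mathfrak p}$. If $\sigma_p$ is unramified and tempered, every such product occurs.

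**(F4) Descent** [Mok]. The representation $\Pi_K^\vee\otimes\psi$ is the base change of a cuspidal $\pi$ on $G_n$. We may take $\pi$ unramified outside $S$ and holomorphic of weight $(2n;a)$, where $a_i=\kappa_i+i-n-\frac12$. Every cuspidal representation with the same tame eigenvalues has this base change and is everywhere tempered. Note that $\rho_\pi=W\otimes\xi$.

From now on $a$ is this partition.

**Lemma 4.1.** *Let $F_i$ be $U$-ordinary overconvergent forms of fixed level and weights $k+t_ih$, with $t_i\to0$ $p$-adically. If their expansions converge uniformly, then $A^{-t_i}F_i$ converges on some $X(v)$ with $v>0$.*

*Proof.* Choose a basis of the ordinary part near $t=0$, using (F1). Finitely many Fourier coefficients determine the coordinates in this basis at $t=0$. They therefore do so continuously near $t=0$. ∎

## 5. Overconvergent Siegel Eisenstein series

For even $k$, let $I_m(k)$ be the space of smooth functions on $G_m(\mathbb Q_S)$ with
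$$f([d]n(b)g)=\xi(\det d)\,|\det d|_K^{k/2}f(g).$$
By (S), $\xi\xi^c$ is non-trivial at each prime of $S$. Hence **$I_m(k)$ is irreducible for every $k$** [KS].

Let $w_0$ be the long Weyl element. For invertible $\beta$, let $\mathcal W_\beta(f)$ be the Fourier transform of $b\mapsto f(w_0n(b))$ at $\beta$. It is a stable integral, hence a finite sum, and
$$\mathcal W_\beta([d]f)=\xi(\overline{\det d})^{-1}|\det d|_K^{m-k/2}\,\mathcal W_{d^*\beta d}(f).\tag{5.1}$$

For a Schwartz function $\phi$ there is a section $f_\phi$, supported in the big cell, with $\mathcal W_\beta(f_\phi)=\phi(\beta)$. We always take $\phi$ supported on invertible matrices. Eisenstein series built from $f_\phi$ then have no singular Fourier coefficients at $g=[y]$.

Put $\xi_0=\xi|_{\mathbb A_{\mathbb Q}^\times}$ and
$$b_i(k)=\Gamma(k-i)(2\pi\sqrt{-1})^{i-k}L^S(k-i,\xi_0\varepsilon^i).$$
For $k>2m$, let $E_m^k(f)$ be the holomorphic Siegel Eisenstein series, spherical outside $S$, multiplied by $\prod_{0\le i<m}b_i(k)$. By [Sh, §§13, 18], its coefficients for $\beta>0$ are
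$$c_m\,\mathcal W_\beta(gf)\det(\beta)^{k-m}\prod_{\ell\notin S}F_\ell(\beta,\xi_0(\ell)\ell^{-k}),$$
with $c_m\neq0$ algebraic and independent of $k$. Moreover
$$\Phi E_m^k(f)=b_{m-1}(k)\,E_{m-1}^k(f|_{G_{m-1}}).\tag{5.2}$$

The Siegel polynomial $F_\ell(\beta,Y)\in\mathbb Z[Y]$ has constant term $1$ and degree $v_\ell(\det\beta)$. It satisfies the standard identities (see [Sh, Ik])
$$F_p(\beta,Y)=(p^mY)^{v_p(\det\beta)}F_p(\beta,p^{-2m}Y^{-1}),\qquad F_\ell(T\oplus\beta',Y)=F_\ell(\beta',\ell^{\operatorname{rk}T}Y),\tag{5.3}$$
where $T$ is unimodular of even rank.

**Proposition 5.1.** *For every even integer $k$ there is a $G_m(\mathbb Q_S)$-equivariant map $\mathcal E_m^k$ from $I_m(k)$ to ordinary overconvergent forms of weight $k$, with the following properties.*

*(i) For $\beta>0$, the coefficients of $\mathcal E_m^k(f)$ are*
$$a(\beta,g)=c_m\mathcal W_\beta(gf)\,\xi_0(p)^{v_p(\det\beta)}\langle\det\beta\rangle^{k-m}\prod_{\ell\notin S\cup\{p\}}F_\ell(\beta,\xi_0(\ell)\ell^{-k}).$$

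*(ii) We have $\Phi\mathcal E_m^k(f)=b^*_{m-1}(k)\,\mathcal E_{m-1}^k(f|_{G_{m-1}})$ for a scalar $b^*_{m-1}(k)$, which is non-zero for $k\gg0$.*

*(iii) If $d\in\mathrm{GL}_m(R[1/p])$ and both $\beta$ and $d^*\beta d$ lie in $\mathrm{Herm}_m(R)$, then*
$$a(d^*\beta d,[d]^{-1}g)=\xi_p(\det d)\,\langle N\det d\rangle^{k/2}a(\beta,g).$$

*(iv) For a flat family of sections $f_k$, the forms $A^{-t}\mathcal E_m^{k+th}(f_{k+th})$ converge to $\mathcal E_m^k(f_k)$ on some $X(v)$ as $t\to0$ $p$-adically.*

*Proof.* Following Serre, let $k'=k+th$, with $t\to0$ $p$-adically and $t\to+\infty$. Consider $E_m^{k'}(f_{k'})$.

The values of $f_{k'}$ vary through powers of $S$-units. So the $\mathcal W_\beta(gf_{k'})$ are bounded and converge uniformly. By (5.3), with $e=v_p(\det\beta)$,
$$p^{e(k'-m)}F_p(\beta,\xi_0(p)p^{-k'})\equiv\xi_0(p)^e\pmod{p^{k'-2m}}.$$
So the non-singular coefficients converge uniformly to (i).

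The characters $\xi_0\varepsilon^i$ are non-trivial of conductor prime to $p$. By the functional equation and the Kummer congruences, $b_i(k')$ has a limit $b_i^*(k)$. For large $k$, this limit is $b_i(k)$ times a non-zero Euler factor.

Every singular $\beta$ is $\mathrm{GL}_m(R)$-equivalent to some $\mathrm{diag}(0,\beta')$. So (5.2) gives uniform convergence of all coefficients, and also (ii).

For invertible $\beta$, (iii) follows from (i), (5.1) and the product formula. For singular $\beta$, bring both matrices to the form $\mathrm{diag}(0,\beta')$ with $\beta'$ invertible. Then $d$ is block triangular, and (ii) reduces us to the invertible case.

By (iii) and (4.1), the limit expansion is a $U$-eigenvector whose eigenvalue $\xi(\mathfrak p)^m$ is a root of unity. The operator $U$ does not increase the norm of expansions. Hence the ordinary projections of the $E_m^{k'}(f_{k'})$ have the same limit. Lemma 4.1 now gives overconvergence, and also (iv). ∎

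**Lemma 5.2.** *There is a $\Gamma_0(p)$-invariant section $f_p$ at $p$ such that, for all $f$, the form $\mathcal E_{2n}^{2n}(f)$ is the classical Siegel Eisenstein series at the central point $s=0$ attached to $f\otimes f_p$.*

*Proof.* At $s=0$, the representations of $G_{2n}(\mathbb Q_p)=\mathrm{GL}_{4n}(\mathbb Q_p)$ induced from $\xi$ and from $(\xi^c)^{-1}$ are irreducible and isomorphic. By uniqueness of the functionals $\mathcal W_\beta$ [KS], and by (5.1), the two families of functionals differ by a constant times $\xi_0(p)^{v_p(\det\beta)}$. Transporting the big-cell section gives $f_p$ with
$$\mathcal W_\beta(f_p)=\mathrm{const}\cdot\xi_0(p)^{v_p(\det\beta)}\,\mathbf 1_{\beta\text{ integral}}.$$

The Eisenstein series is regular at $s=0$. It is a holomorphic form, because the weight $2n$ vector at infinity is then a lowest weight vector. After scaling $f_p$, its non-singular coefficients are those of Proposition 5.1(i).

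So the two forms agree for $f=f_\phi$. Both depend equivariantly on $f$, and $I_{2n}(2n)$ is irreducible. ∎

**Lemma 5.3.** *For even $w\gg0$, finitely many forms $\mathcal E_n^w(f)$ have no common zero on $X(v)$, for some level and some $v>0$.*

*Proof.* Consider a stratum of type $G_j$, where $0\le j\le n$. By Proposition 5.1(ii), the restrictions of our forms to it include all the $\mathcal E_j^w(f')$. These are not all zero, by (i), and they are classical, by (F2).

Their common zero set in the symmetric domain is closed. It is stable under $SU(j,j)(\mathbb Z[1/S])\cap\Gamma_0(p)$, which is dense in $SU(j,j)(\mathbb R)$. So it is empty.

Thus the forms $\mathcal E_n^w(f)$ have no common zero on the tower of the $X(0)$. By noetherianity, finitely many of them have none on $X(0)$ at some level. The same then holds on $X(v)$ for small $v$. ∎

## 6. The tower

### Differential operators

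Fix $r\ge0$. Write matrices of size $2n+r$ as
$$\beta=\begin{pmatrix}\beta_1&x\\y&\beta_2\end{pmatrix},$$
with $\beta_1$ of size $n+r$. The ring $\mathbb C[\beta]$ is the generalized Verma module of scalar weight $2n$. Its lowering operators are
$$\Delta_{ij}=\sum_{u,v}\beta_{uv}\partial_{iv}\partial_{uj}+2n\,\partial_{ij}.$$
Let $\Delta^{(1)}$ and $\Delta^{(2)}$ denote those with both indices in the first and second block, respectively. A Levi-equivariant polynomial $P$ killed by both sets defines a covariant operator $F\mapsto(P(\partial)F)|_{G_{n+r}\times G_n}$. This is Ibukiyama's construction [Ib].

**Lemma 6.1.** *There is a unique polynomial $P_r$, killed by $\Delta^{(2)}$, that equals $S_a(x)\otimes S_a({}^ty)$ at $\beta_2=0$. It has the following properties.*

*(i) It defines a covariant operator from weight $2n$ to weight $(2n;a)\boxtimes(2n;a)$.*

*(ii) Setting the first row and column of $\beta$ to zero gives $P_{r-1}$.*

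*(iii) Fix $\beta_1=T$. Every $\mathrm{GL}_n^2$-equivariant polynomial $h_0(x,y)$ of type $S_a\boxtimes S_a$ that is killed by $\Delta^{(2)}$ is obtained from $P_r$ by a linear form on the first weight space.*

We call such an $h_0$ *pluriharmonic*.

*Proof.* As a $\mathrm{Lie}(G_n)$-module, $\mathbb C[\beta]$ is induced from $\mathbb C[\beta_1,x,y]$. It is therefore filtered by generalized Verma modules with lowest weights $(\det^n\otimes S_b)\boxtimes(\det^n\otimes S_{b'})$. These are holomorphic discrete series, so they are irreducible. Distinct pairs $(b,b')$ have distinct infinitesimal characters. So the module is a direct sum of them.

Hence setting $\beta_2=0$ maps $\ker\Delta^{(2)}$ isomorphically onto $\mathbb C[\beta_1,x,y]$. The same holds with $\beta_1$ specialized to $T$. This gives existence, uniqueness, equivariance and (ii). With Cauchy's formula it also gives (iii).

For (i) we must show $\Delta^{(1)}P_r=0$. This polynomial lies in $\ker\Delta^{(2)}$. By $\mathrm{GL}_n$-homogeneity, its restriction to $\beta_2=0$ has degree $|a|$ in $x$. By $\mathrm{GL}_{n+r}$-homogeneity, it has total degree $|a|-1$ in $(\beta_1,x)$. So the restriction is zero, and hence so is the polynomial. ∎

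We also need the solution of the basis problem in large weight.

**(F5)** ([Li], with [KV] at infinity.) For even $k\gg0$, every cusp form on $G_n$ of weight $(k;a)$, unramified outside $S$, is a sum of theta series
$$\vartheta(z,g)=\sum_{x\in M_{k\times n}(R)}(\omega(g)\phi_1)(x)\,h_0(x,x^*)\,e^{2\pi i\operatorname{tr}(x^*T^{-1}xz)}.$$
Here $T\in\mathrm{GL}_k(R)$ is positive definite, $h_0$ is pluriharmonic, $\phi_1$ is a Schwartz function at $S$, and $\omega$ is the Weil representation.

Indeed, lift a cuspidal representation to the definite group $U(k)$ and back, with spherical data outside $S$. The Rallis inner product formula in the convergent stable range shows that the result is a non-zero vector of the same representation. The lattices that occur are free, because $R$ is principal.

### Definition and properties of the tower

By (F3) and (F4), $\pi$ contains a holomorphic form $F_\pi$ of level $\Gamma_0(p)$ with $\bar U$-eigenvalue $\xi(\bar{\mathfrak p})^n\delta^+(p)$.

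Define a linear form $\mathcal L$ on overconvergent forms of weight $(2n;a)$ on $G_n$ as follows. First average down to the level of $F_\pi$ at $S$. Then project to the generalized eigenspace of $F_\pi$ for $\bar U$ and the tame operators. This space is finite-dimensional. Finally apply a linear form that is non-zero on $F_\pi$. Thus $\mathcal L$ is continuous at each level and radius.

For $f\in I_{2n+r}(2n)$, put
$$\mathcal F_r(f)=\big(P_r(\partial)\,\mathcal E^{2n}_{2n+r}(f)\big)\big|_{G_{n+r}\times G_n},\qquad\Theta_r(f)=(1\otimes\mathcal L)\,\mathcal F_r(f).$$
Then $\Theta_r(f)$ is an overconvergent form of weight $(2n;a)$ on $G_{n+r}$. By Proposition 5.1(ii) and Lemma 6.1(ii),
$$\Phi(g\,\Theta_r(f))\in\operatorname{Im}\Theta_{r-1}\qquad\text{for all }g\in G_{n+r}(\mathbb Q_S),\ r\geq1.\tag{6.1}$$

**Proposition 6.2.** *The form $\Theta_r(f)$ lies in the generalized eigenspace with $U$-eigenvalue $\xi(\mathfrak p)^{n+r}\delta^+(p)$ and with the tame eigenvalues of*
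$$(W\otimes\xi)\ \oplus\ \bigoplus_{j=0}^{r-1}(X_j\oplus Y_j),\qquad X_j=\xi(-j),\quad Y_j=\xi\theta(j+1).\tag{6.2}$$

*Proof.* Let $v\notin S\cup\{p\}$ be split, and consider the degenerate principal series of weight $k$ at $v$. Restrict sections to the open dense $G_{n+r}\times G_n$-orbit on the Lagrangian Grassmannian. This embeds the representation into the normalized induction
$$\mathrm{Ind}^{G_{n+r}}_{\mathrm{GL}_r\times G_n}\big(\xi|\det|_K^{(k-2n-r)/2}\otimes C^\infty(G_n)\big).$$
The two copies of $G_n$ act by left and right translation, with the twist $\xi/\xi^c$.

On bi-invariant functions, left and right convolution by a spherical function agree. So the spherical section satisfies $(T\otimes1)f_v=(1\otimes T^\sharp)f_v$ for each tame $T$ at $v$. Here $T\mapsto T^\sharp$ is dual to a map of Satake parameters which, at $k=2n$, is
$$\sigma\mapsto(\sigma^\vee\otimes\xi/\xi^c)\ \boxplus\ \mathop{\boxplus}_{j<r}\big(\xi|\cdot|^{-j-1/2}\boxplus(\xi^c)^{-1}|\cdot|^{j+1/2}\big).$$
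This relation holds for the classical series. It passes to the limit in Proposition 5.1, whose construction still works with $v$ added to $S$. Applying $P_r(\partial)$ and $\mathcal L$ gives (6.2).

For $U$, put $d_1=\mathrm{diag}(\varpi1_{n+r},1_n)$ and $d_2=\mathrm{diag}(1_{n+r},\bar\varpi1_n)$. By (4.1), the $(\beta_1,\beta_2)$-coefficients of $(U\otimes1)\mathcal F_r$ and $(1\otimes\bar U)\mathcal F_r$ are, up to their normalizing factors,
$$\sum_xP_r(d_i^*\beta d_i)\,a(d_i^*\beta d_i,[d_i]^{-1}g),\qquad i=1,2.$$
Both sums run over $x\in\bar\varpi^{-1}M_{(n+r)\times n}(R)$. In both, $P_r(d_i^*\beta d_i)=(\varpi\bar\varpi)^{|a|}P_r(\beta)$.

Apply Proposition 5.1(iii) with $d=d_2^{-1}d_1$. The powers of $\langle\varpi\bar\varpi\rangle$ cancel against the normalizing factors, leaving
$$(U\otimes1)\mathcal F_r=\xi(\mathfrak p)^{n+r}\xi(\bar{\mathfrak p})^{-n}\,(1\otimes\bar U)\mathcal F_r.$$
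Now apply $\mathcal L$. ∎

**Proposition 6.3.** *If $L(\frac12,(\Pi\otimes\chi)_K)=0$, then $\Theta_0=0$.*

*Proof.* By Lemma 5.2, $\mathcal F_0(f)$ is classical. It is the restriction of a Siegel Eisenstein series at $s=0$.

A non-cuspidal holomorphic eigenform of weight $(2n;a)$ has, by its constant term, a Satake parameter of absolute value $v^{\kappa_n}$ at split $v$. Since $\pi$ is tempered, the classical generalized eigenspace of $\pi$ consists of cusp forms. It therefore suffices to show that $\mathcal F_0(f)$ is orthogonal, in its second variable, to each of these.

By the doubling identity, such an integral is the value at $s=0$ of
$$\frac{L^{Sp}(s+\frac12,\mathrm{BC}\,\pi\otimes\xi^c)}{\prod_{i=0}^{2n-1}L^{Sp}(2s+2n-i,\xi_0\varepsilon^i)}$$
times local zeta integrals at $S\cup\{p,\infty\}$. The local integrals converge at $s=0$ for tempered representations [Ya], and the denominator is non-zero there. Finally $\mathrm{BC}\,\pi\otimes\xi^c=(\Pi\otimes\chi)_K$, so the numerator vanishes. ∎

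**Proposition 6.4.** *We have $\Theta_r\neq0$ for some $r$.*

*Proof.* Suppose all $\Theta_r$ vanish. Let $k=n+r$ be even and large, and let $\vartheta$ be as in (F5), with data $T,\phi_1,h_0$. For $\beta_1=T$, put $\beta'=\beta_2-x^*T^{-1}x$.

Choose a non-zero Schwartz function $\phi_2$ on $\mathrm{Herm}_n(\mathbb Q_S)$, supported on invertible matrices. Choose $\phi$ such that $\phi(\beta)=\phi_1(x)\phi_2(\beta')$ whenever $\beta_1=T$.

Over $R$, the matrix $\beta$ is equivalent to $T\oplus\beta'$. Combine Proposition 5.1(i), the second identity of (5.3), and Lemma 6.1(iii). They show that a component of the coefficient of $\mathcal F_r(f_\phi)$ at $(\beta_1,g_1)=(T,1)$ is a non-zero multiple of
$$\vartheta\cdot\mathcal E_n^{2n-k}(f_{\phi_2}).$$
By (5.1), this identity of expansions holds at every $g_2=[y]$. So it is an identity of overconvergent forms.

Hence $\mathcal L$ kills this product and all its $G_n(\mathbb Q_S)$-translates. By (F5) and the irreducibility of $I_n(2n-k)$,
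$$\mathcal L\big(F\cdot\mathcal E_n^{2n-k}(f')\big)=0\tag{6.3}$$
for every section $f'$ and every classical cusp form $F$ of weight $(k;a)$ that is unramified outside $S$.

Fix $w$ as in Lemma 5.3. Let $F_0$ be such a cusp form, of weight $(2n-w+ih;a)$. Apply (6.3) with $k=2n-w+th$ and $F=F_0A^{t-i}$. Let $t\to+\infty$ while $t\to0$ $p$-adically. Proposition 5.1(iv) gives
$$\mathcal L\big(F_0A^{-i}\cdot\mathcal E_n^w(f')\big)=0.$$
By density, $\mathcal L(F\cdot\mathcal E_n^w(f'))=0$ for every overconvergent cusp form $F$ of weight $(2n-w;a)$.

By Lemma 5.3 we can write $1=\sum_iu_i\,\mathcal E_n^w(f_i')$ with $u_i$ overconvergent of weight $-w$. Then
$$\mathcal L(F_\pi)=\sum_i\mathcal L\big(u_iF_\pi\cdot\mathcal E_n^w(f_i')\big)=0,$$
contrary to the choice of $\mathcal L$. ∎

## 7. Proof of Theorem B

Assume the central value vanishes. Let $r$ be minimal with $\Theta_r\ne0$, and put $m=n+r$. Proposition 6.3 gives $r\ge1$. By (6.1), the image of $\Theta_r$ is cuspidal. So there is an overconvergent cuspidal eigenform with the eigenvalues of Proposition 6.2.

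At each $v\mid p$, define submodules of the $(\varphi,\Gamma)$-modules of the constituents of (6.2) by
$$D^+(W\xi)=\mathcal D^+\otimes\xi,\qquad D^+(X_j)=D(X_j),\qquad D^+(Y_j)=0.$$
Their ranks add up to $m$. Let $\mathcal R(\delta_v)$ be the tensor product of their determinants. We will use the following fact.

**(∗)** The crystalline Frobenius eigenvalue of $\mathcal R(\delta_v)$ occurs exactly once in the $m$-th exterior power of (6.2).

Indeed, $X_j$, $W\xi$ and $Y_j$ have motivic weights $2j$, $-1$ and $-2j-2$. A product of $m$ eigenvalues with the required absolute value must use all the $X_j$ and $n$ eigenvalues of $W\xi$. Condition (3) for a good prime then gives (∗).

**Step 1: a family.** By (F1), the eigensystem is a point $y_0$ of a cuspidal family over a smooth connected affinoid curve $\mathcal Y$, of weight $(2n+th;a)$ and constant slope. By (F2), the points above large positive integers $t$ are classical. They accumulate at $y_0$.

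Interpolating traces [Ch, §7] gives a pseudocharacter on $\mathcal Y$. After passing to a finite cover and shrinking, it is the trace of a representation $\rho$ of $G_{K,Sp}$ on a free $\mathcal O(\mathcal Y)$-module. We may take $\rho$ to be a direct sum of generically absolutely irreducible representations. Its fibre at $y_0$ has semisimplification (6.2).

**Step 2: periods.** We claim that, for any choice of lattice,
$$\mathrm{Hom}\big(\mathcal R(\delta_v),\textstyle\bigwedge^mD(\rho_{y_0}|_{G_{K_v}})\big)\ne0\qquad(v=\mathfrak p,\bar{\mathfrak p}).\tag{7.1}$$
The idea is Kisin's interpolation of crystalline periods.

Let $\delta_y$ send $p$ to the $U$-eigenvalue at $y$, and send $u\in\mathbb Z_p^\times$ to $u^{-H(\lambda_y)}$. This is an analytic family of characters. At $y_0$, the numbers $-\lambda_i+i-1$ are the $-\kappa_i-\frac12$ together with $0,\dots,r-1$. So $\delta_{y_0}=\delta_{\mathfrak p}$.

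Let $y$ be classical with $t$ large. By (F3), $p^{H(\lambda_y)}\delta_y(p)$ is a product of $m$ Frobenius eigenvalues. All slopes lie between the extreme Hodge–Tate weights. So these $m$ eigenvalues have slopes $-th/2+O(1)$, and the others have slopes $th/2+O(1)$.

The first $m$ therefore span a subspace stable under monodromy. Its top exterior power is a crystalline period. It lies in $\mathrm{Fil}^{H(\lambda_y)}$, since $H(\lambda_y)$ is the smallest jump. Thus there is a non-zero map $\mathcal R(\delta_y)\to\bigwedge^mD(\rho_y)$.

The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change [KPX]. So the existence of such a map is a Zariski closed condition on $y$. This proves (7.1) at $\mathfrak p$.

At $\bar{\mathfrak p}$, use $\rho_y^c\simeq\rho_y^\vee(1)$ and the characters $\delta_y\cdot(\det\rho_y|_{G_{K_{\mathfrak p}}})^{-1}(m)$. They specialize to $\delta_{\bar{\mathfrak p}}$ because $\mathcal D^+$ is Lagrangian.

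**Step 3: an extension.** Let $\rho'$ be the summand of $\rho$ whose fibre at $y_0$ contains $X_0$. We claim that this fibre has a constituent outside $\{X_j\}$.

Suppose not. At almost all classical $y$, the representation $\rho'_y$ is irreducible. By (F3) it is pure, of a bounded weight $w_y$. The integer $w_y\dim\rho'$ is the sum of the Sen weights of $\det\rho_y'$ at $\mathfrak p$ and $\bar{\mathfrak p}$. This sum is analytic in $y$ and takes finitely many values on a dense set, so it is constant. Evaluating at $y_0$ gives $w_y\ge0$.

By the block structure in (F3), $\rho_y'(1)$ is then also a constituent of $\rho_y$. This holds for infinitely many $y$, so $\rho'(1)$ is generically a summand of $\rho$. Hence $\xi(1)$ occurs in (6.2). This is false, since $\theta_K\ne1$ and $W|_{G_K}$ is irreducible of dimension at least $2$.

The representation (6.2) is multiplicity free. Ribet's lemma in Bellaïche's form [Be] says that the directed graph of non-split extensions between constituents, occurring in reductions of lattices of $\rho'$, is strongly connected. So, for a suitable lattice, $\rho_{y_0}$ has a non-split subquotient
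$$0\to Z\to B\to X\to0,$$
where $X=X_i$ for some $i$, and $Z$ is $W\xi$ or some $Y_j$. Let $c\in H^1(G_{K,Sp},Z\otimes X^{-1})$ be its class.

**Step 4: local conditions.** Fix $v\mid p$. We show that $c_v$ dies in $H^1(D^-(Z)\otimes X^{-1})$, where $D^-(Z)=D(Z)/D^+(Z)$.

Triangulate each constituent compatibly with its submodule $D^+$. Then $\bigwedge^mD(\rho_{y_0})$ is filtered by modules $\bigwedge^bD(B)\otimes\mathcal N$. Here $\mathcal N$ has rank one and is built from the other constituents. By (7.1), $\mathcal R(\delta_v)$ maps non-trivially to one of these modules.

A non-zero map between crystalline modules of rank one preserves the Frobenius eigenvalue. So (∗) forces $b=\operatorname{rk}D^+(Z)+1$, and forces $\mathcal N$ to be the product of the other $\det D^+$. We obtain a non-zero map
$$\det D^+(Z)\otimes D(X)\longrightarrow\textstyle\bigwedge^bD(B).$$

Consider the exact sequence
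$$0\to\textstyle\bigwedge^bD(Z)\to\bigwedge^bD(B)\to\bigwedge^{b-1}D(Z)\otimes D(X)\to0.$$
By (∗), our map does not land in the first term. Again by (∗), its projection to the last term is a non-zero multiple of the natural inclusion. So that inclusion lifts. This says that $c_v$ dies under the wedge map
$$D(Z)\otimes X^{-1}\to\textstyle\bigwedge^bD(Z)\otimes\det D^+(Z)^{-1}\otimes X^{-1}.$$
The image of this map is $D^-(Z)\otimes X^{-1}$. Its cokernel has $H^0=0$, once more by (∗). Hence $c_v$ already dies in $H^1(D^-(Z)\otimes X^{-1})$.

If $Z=W\xi$, then $c$ is a non-zero element of $\mathrm{Sel}(W(i))$. If $Z=Y_j$, it is a non-zero element of $\mathrm{Sel}(\theta(i+j+1))$. This proves Theorem B, and with it Theorem A. ∎
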